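# Function values are enough for $L_1$-approximation of convex classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for a symmetric convex class of functions, recovery in $L_1$ from point values is as accurate as recovery from arbitrary linear measurements. If the Gelfand widths or the entropy numbers of the class decay like $n^{-\alpha}(\log n)^\beta$ with $\alpha>1$, then so do its sampling numbers. In $L_p$ the loss is at most $n^{1-1/p}$. This is sharp for entropy numbers for all $p$, and for Gelfand widths for $1\le p\le2$, where it matches the bound of Novak and Woźniakowski on the power of function values. The proof rests on a dimension-free subsampling theorem for sums of arbitrary seminorms. In particular, every sum of seminorms on $\mathbb R^d$ is approximated within a factor $1\pm\delta$ by a reweighted sum of $O(d/\delta^2)$ of its terms.

## 1. Introduction

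How much is lost when a function must be recovered from its values instead of from arbitrary linear measurements? This question motivates much of the work on frame subsampling, including that of Bartel, Schäfer and Ullrich [BSU].

Let $(D,\mu)$ be a $\sigma$-finite measure space and $1\le p\le\infty$. Functions may be real or complex, and all linear algebra is over $\mathbb R$. A nonempty set $F$ of measurable functions on $D$ is **admissible in $L_p$** if

- $F$ is convex, $F=-F$, and $F$ is bounded in $L_p(\mu)$;
- there is a countable $F_0\subset F$ such that each $f\in F$ is the limit, pointwise on $D$ and in $L_p$, of a sequence in $F_0$.

The second condition ties point values to $L_p$-classes. Both hold for the unit ball of any separable Banach space of functions that has continuous point evaluations and embeds continuously into $L_p$.

The **sampling numbers** of $F$ are
$$g_n(F,L_p)=\inf_{x_1,\dots,x_n\in D}\ \inf_{\varphi}\ \sup_{f\in F}\|f-\varphi(f(x_1),\dots,f(x_n))\|_p,$$
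where $\varphi$ is an arbitrary map. For a seminorm $N$ on $\operatorname{span}F$, the **Gelfand widths** are
$$c_n(F,N)=\inf_{\operatorname{codim}E\le n}\ \sup_{f\in F\cap E}N(f),$$
where $E$ ranges over subspaces of $\operatorname{span}F$. We write $c_n(F,L_p)$ when $N=\|\cdot\|_p$. Up to a factor 2, this is the least error achievable with $n$ arbitrary linear measurements, and $c_{2n}\le g_n$. The **entropy number** $e_n(F,L_p)$ is the infimum of the $r$ such that $2^n$ balls of radius $r$ in $L_p$ cover $F$.

### Previous results

*Sampling in $L_2$.* Krieg and Ullrich [KU], Nagel, Schäfer and Ullrich [NSU], and finally Dolbeault, Krieg and Ullrich [DKU] compared $g_n(F,L_2)$ with the Kolmogorov widths $d_n(F,L_2)$. A bound $n^{-\alpha}(\log n)^\beta$ with $\alpha>1/2$ passes from $d_n$ to $g_n$. Constructive versions based on the Batson–Spielman–Srivastava theorem [BSS] are in [BSU, CDKU].

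*Other norms.* For probability measures, [KPUU] gives $g_{Cn}(F,L_p)\le Cn^{(1/2-1/p)_+}d_n(F,\ell_\infty(D))$. In the uniform norm, M. Ullrich [U] proved a sharp bound of $g_n$ by entropy numbers, with a loss of order $n$. Bounds from sparse recovery [JUV, DT] require a suitable dictionary.

*Comparison with arbitrary measurements.* Kolmogorov widths describe approximation from a fixed subspace. Passing to Gelfand widths through the general inequality $d_n\le(1+\sqrt n)c_n$ costs a factor $\sqrt n$ for every $p$. Novak and Woźniakowski [NW] asked for the exact loss. Their power function $\ell(r,p)$ is the infimum of $r^{-1}$ times the polynomial rate of $g_n$, over Banach spaces for which $c_n$ has rate $r$. For $1\le p\le 2$ they proved
$$\ell(r,p)=0\quad(r\le1),\qquad \ell(r,p)\le 1-\frac1r\Big(1-\frac1p\Big)\quad(r>1).\tag{1}$$
The results above give equality for $p=2$. To my knowledge, no matching bound was known for $p<2$.

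*Sparsification.* Reis and Rothvoss [RR] showed that a sum $\sum_i|\langle a_i,x\rangle|$ on $\mathbb R^d$ has a $(1\pm\delta)$-sparsifier with $O(d/\delta^2)$ terms, removing the logarithm in Talagrand's bound [T]. See [SZ] for $\ell_p$ versions. For sums of arbitrary seminorms, Jambulapati, Lee, Liu and Sidford [JLLS] obtained $O(\delta^{-2}d\log(d/\delta)\log^{5/2}d)$ terms.

### New results

For a nonincreasing sequence $s_k\ge0$, $n\ge1$ and $\alpha>1$, put
$$s_n^*=\Big(\sum_{j\ge0}\sqrt{2^j s_{2^jn}}\Big)^2,\qquad s_n^{(\alpha)}=\sup_{k\ge n}\,(k/n)^\alpha s_k .$$
Then $s_n\le s_n^*\le\kappa_\alpha s_n^{(\alpha)}$, where $\kappa_\alpha=(1-2^{(1-\alpha)/2})^{-2}$. Throughout, $C$ denotes absolute constants and $C_\alpha$ denotes constants depending only on $\alpha$.

**Theorem A.** *Let $1\le p\le\infty$ and let $F$ be admissible in $L_p$. For all $n\ge1$ and $\alpha>1$,*
$$g_{Cn}(F,L_p)\le C\,n^{1-1/p}\,c_n^*(F,L_p),\qquad g_{Cn}(F,L_p)\le C_\alpha\, n^{1-1/p}\,e_n^{(\alpha)}(F,L_p).$$

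**Corollary 1.** *Let $F$ be admissible in $L_p$, and let $\psi(n)=n^{-\alpha}\log^\beta(n+1)$ with $\alpha>1$ and $\beta\in\mathbb R$.*

*(a) For $p=1$, the statements $g_n=O(\psi(n))$, $c_n=O(\psi(n))$ and $e_n=O(\psi(n))$ are equivalent.*

*(b) For every $p$, each of $c_n=O(\psi(n))$ and $e_n=O(\psi(n))$ implies $g_n=O(n^{1-1/p}\psi(n))$.*

Thus, for separable spaces, the upper bound in (1) is the exact value for all $1\le p\le2$ and $r>1$. Section 7 shows that the exponent $1-1/p$, the condition $\alpha>1$ and the form of $c_n^*$ are sharp. If entropy is measured in the uniform norm, every positive rate is allowed.

**Corollary 2.** *Let $\mu$ be a probability measure and $\alpha>0$. Let $F$ be a symmetric convex set of measurable functions bounded by 1, with $e_k(F,\ell_\infty(D))\le k^{-\alpha}$ for $k\ge1$. Then $g_n(F,L_1)\le C_\alpha n^{-\alpha}$.*

These results follow from a Marcinkiewicz–Zygmund inequality for infinite-dimensional classes.

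**Theorem B.** *Let $\mu$ be a probability measure, $F$ admissible in $L_1$, $n\ge1$, $\varepsilon>c_n^*(F,L_1)$ and $0<\delta\le1$. There are $m\le Cn/\delta^2$ points $x_i$ and weights $\lambda_i\ge0$ with $\sum\lambda_i\le12$ such that*
$$\Big|\sum_{i=1}^m\lambda_i|f(x_i)|-\|f\|_1\Big|\le\delta\,(\|f\|_1+\varepsilon)\qquad(f\in F).$$

Taking $\delta=1/2$ and repeating each $x_i$ exactly $\lceil m\lambda_i\rceil$ times gives at most $13m$ points $z_j$ with $\|f\|_1\le\frac2m\sum_j|f(z_j)|+\varepsilon$ on $F$. This is an $L_1$ counterpart, for whole classes, of the unweighted lower inequality in [BSU].

The underlying subsampling theorem is the following.

**Theorem C.** *Let $(X,\|\cdot\|)$ be a finite-dimensional normed space with unit ball $G$. Let $N_1,\dots,N_M$ be seminorms on $X$ with sum $N$. Let $n\ge1$, $\varepsilon>c_n^*(G,N)$ and $0<\delta\le1$, and let $a_i\ge0$ satisfy $\sum a_i\le1$. There are weights $w_i\ge0$, at most $Cn/\delta^2$ of them nonzero, such that $\sum w_ia_i\le6$ and*
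$$\Big|\sum_iw_iN_i(x)-N(x)\Big|\le\delta\,(N(x)+\varepsilon\|x\|)\qquad(x\in X).$$
*With $C\dim X/\delta^2$ nonzero weights, the right side can be replaced by $\delta N(x)$.*

The last statement removes all logarithms from the bound of [JLLS]. It has the optimal order, already for graph cuts (see [RR]). Through the Lovász extension it covers hypergraph cuts and sums of nonnegative symmetric submodular functions vanishing on the empty set.

Our results are existence theorems: we give no efficient way to find the points. For $2<p<\infty$ we do not determine the optimal exponent relative to Gelfand widths. It lies between $1/2$, by [NW], and $1-1/p$.

**Sources of the method.** Using the volume of a Minkowski difference as a potential, and exploiting its convexity in each weight, is the idea of Reis and Rothvoss [RR], who treat segments. We also follow their iteration of partial colorings. We obtain the coloring by maximizing a two-sided barrier in the spirit of [BSS]; see [V] for a variational approach to spectral sparsification. Our argument works for arbitrary bodies and replaces the dimension by a mixed volume. The dyadic splitting in Lemma 4 follows [KU], and the change of density in Section 6 is modeled on Lewis [L].

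## 2. Volume inequalities

A *body* is a compact convex set $K=-K$ in $\mathbb R^d$, possibly with empty interior. Its volume is $|K|$. Bodies correspond to seminorms through $h_K(x)=\max_{z\in K}\langle z,x\rangle$, and this correspondence preserves sums and order.

For bodies $W,K$ with $|W|>0$, put
$$P(W,K)=\frac{d}{ds}\Big|_{s=0^+}|W+sK|,\qquad\tau(W,K)=\frac{P(W,K)}{|W|}.$$
We use the following classical facts [S, Chapters 5 and 7].

- For any bodies $W,K$, the volume $|W+sK|$ is a polynomial in $s\ge0$ with nonnegative coefficients and degree at most $\dim K$.
- $P(W,K)$ is $d$ times the mixed volume $V(K,W,\dots,W)$. It is additive and positively homogeneous in $K$, and monotone in both arguments. Also $\tau(\theta W,K)=\tau(W,K)/\theta$.
- If $W$ is a polytope with facets $A_j$ and outer unit normals $u_j$, then $P(W,K)=\sum_jh_K(u_j)\operatorname{vol}_{d-1}(A_j)$.
- (Brunn–Minkowski) $|(1-t)W+tW'|\ge|W|^{1-t}|W'|^t$ for $0\le t\le1$.

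Write $W\ominus K=\{z:z+K\subset W\}$.

**Lemma 1.** *Let $|W|>0$, $\tau=\tau(W,K)$ and $s\ge0$.*

*(a) $|W|(1+s\tau)\le|W+sK|\le|W|e^{s\tau}$.*

*(b) $|W\ominus sK|\ge|W|(1-s\tau)$.*

*(c) $K\subset\tau W$.*

*(d) If $W=W'+bK$ for a body $W'$ and $b>0$, then $\tau\le(\dim K)/b$.*

*Proof.* (a) The polynomial $|W+sK|$ has nonnegative coefficients, and its logarithm is concave by Brunn–Minkowski.

(b) First let $W$ be a polytope. Fix $k_j\in K$ with $\langle k_j,u_j\rangle=h_K(u_j)$. Let $z\in W\setminus(W\ominus sK)$, and let $r\in[0,s)$ be maximal with $z+rK\subset W$. Then $\langle z,u_j\rangle+rh_K(u_j)=h_W(u_j)$ for some $j$, so $z+rk_j\in A_j$. Hence $z$ lies in one of the prisms $A_j-[0,s]k_j$. Their volumes sum to $sP(W,K)$, which proves the claim for polytopes.

In general, for a full-dimensional symmetric polytope $W'\subset W$,
$$|W\ominus sK|\ge|W'\ominus sK|\ge|W'|-sP(W',K)\ge|W'|-sP(W,K).$$
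Let $|W'|\to|W|$.

(c) If $s\tau<1$, then $W\ominus sK$ is nonempty by (b). It is symmetric and convex, so it contains $0$. Thus $sK\subset W$ whenever $s\tau<1$.

(d) For $q(s)=|W'+sK|$ we have $\tau=q'(b)/q(b)\le(\deg q)/b$. ∎

## 3. Subsampling sums of seminorms

Let $N_1,\dots,N_M$ be seminorms on $\mathbb R^d$ with bodies $K_1,\dots,K_M$. Write $N=\sum N_i$, $K=\sum K_i$, and $N_w=\sum w_iN_i$ for $w\in\mathbb R^M$. Let $N_0$ be a further norm, with body $K_0$. Inequalities between such functions are meant pointwise.

**Lemma 2 (partial coloring).** *Let $T>0$ and $T\ge\tau(K_0,K)$. There is $y\in[-1,1]^M$ with at least $M/2$ coordinates in $\{-1,1\}$ such that*
$$|N_y|\le N_0+\frac{16T}{M}N.$$

*Proof.* For $w\in\mathbb R^M$ define
$$W(w)=\{z:\langle z,x\rangle\le N_0(x)+N_w(x)\text{ for all }x\},\qquad v(w)=|W(w)|.$$
The set $W(w)$ is empty or a body. If $v(w)>0$, it contains $0$, and so $N_0+N_w\ge0$. Let $\mathbf 1=(1,\dots,1)$. The function $v$ is upper semicontinuous, because $W(w)$ is monotone in $w$ and $W(w+\eta\mathbf 1)$ decreases to $W(w)$ as $\eta\downarrow0$.

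For $s\ge0$ and a coordinate vector $\mathbf e_i$, the definition gives
$$W(w+s\mathbf e_i)\supset W(w)+sK_i,\qquad W(w-s\mathbf e_i)=W(w)\ominus sK_i,$$
and $W(w+s\mathbf 1)\supset W(w)+sK$. If $v(w)>0$, put $\sigma_i(w)=\tau(W(w),K_i)\ge0$. Lemma 1(a,b) yields
$$v(w+s\mathbf e_i)\ge v(w)\,(1+s\sigma_i(w))\qquad(s\in\mathbb R),\tag{2}$$
$$v(w+s\mathbf 1)\ge v(w)\Big(1+s\sum_i\sigma_i(w)\Big)\qquad(s\ge0).\tag{3}$$

Put $\kappa=32T^2/M^2$. On $[-1,1]^M\times[0,\infty)$ consider
$$\Phi(y,t)=v(t\mathbf 1+y)\,v(t\mathbf 1-y)\,\exp\big(\kappa\|y\|_2^2-4Tt\big).$$
We have $\frac12W(t\mathbf 1+y)+\frac12W(t\mathbf 1-y)\subset W(t\mathbf 1)=K_0+tK$. Brunn–Minkowski and Lemma 1(a) give
$$\Phi(y,t)\le|K_0|^2e^{\kappa M-2Tt},\qquad\text{while}\qquad\Phi(0,0)=|K_0|^2>0.$$
Hence $\Phi$ attains its maximum at some $(y,t)$ with $t\le\kappa M/(2T)=16T/M$. Both volumes are positive there, so $|N_y|\le N_0+tN$.

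It remains to count the coordinates with $|y_i|<1$. Put $\sigma_i^\pm=\sigma_i(t\mathbf 1\pm y)$. Increasing $t$ cannot increase $\Phi$, so (3) with $s\downarrow0$ gives
$$\sum_i(\sigma_i^++\sigma_i^-)\le4T.\tag{4}$$
If $|y_i|<1$, then maximality and (2) give, for all small real $s$,
$$(1+s\sigma_i^+)(1-s\sigma_i^-)\,e^{\kappa(2sy_i+s^2)}\le1.$$
Multiply the inequalities for $s$ and $-s$:
$$\big(1-s^2(\sigma_i^+)^2\big)\big(1-s^2(\sigma_i^-)^2\big)e^{2\kappa s^2}\le1.$$
Letting $s\to0$ gives $(\sigma_i^+)^2+(\sigma_i^-)^2\ge2\kappa$, and hence $\sigma_i^++\sigma_i^-\ge8T/M$. By (4), at most $M/2$ indices satisfy this. ∎

**Lemma 3.** *Let $T\ge\max\{1,\tau(K_0,K)\}$ and $0<\delta\le1$, and let $a_i\ge0$ satisfy $\sum a_i\le1$. There is $w\ge0$ with at most $m=2^{16}T/\delta^2$ nonzero entries such that*
$$|N_w-N|\le\delta(N_0+N),\qquad\sum_iw_ia_i\le6.$$

*Proof.* Put $\tau_i=\tau(K_0,K_i)$ and $b_i=(a_i+\tau_i/T)/2$, so that $\sum b_i\le1$. To keep $\sum w_ib_i$ bounded we add one dimension. On $\mathbb R^d\times\mathbb R$ define
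$$N_0'(x,s)=N_0(x)+|s|,\qquad N_i'(x,s)=N_i(x)+b_i|s|.$$
Their bodies are $K_0'=K_0\times[-1,1]$ and $K_i'=K_i\times[-b_i,b_i]$. Hence $\tau(K_0',K_i')=\tau_i+b_i\le3Tb_i$.

Start with $w=\mathbf 1$. Suppose that the current $w\ge0$ has $M'>m$ nonzero entries and satisfies
$$|N_w'-N'|\le\delta(N_0'+N').\tag{5}$$
Then $N_w'\le2(N_0'+N')$. Evaluating (5) at $(0,1)$ gives $\sum w_ib_i\le3$. Therefore $\tau(\theta K_0',\sum w_iK_i')\le9T/\theta$ for every $\theta>0$.

Take $\theta=17\sqrt{T/M'}$. Apply Lemma 2 to the norm $\theta N_0'$ and the $M'$ seminorms $w_iN_i'$ with $w_i>0$. We obtain $y$ with
$$\Big|\sum_iy_iw_iN_i'\Big|\le\theta N_0'+\frac{144T}{\theta M'}N_w'\le34\sqrt{T/M'}\,(N_0'+N').$$
After replacing $y$ by $-y$ if necessary, at least $M'/4$ coordinates equal $-1$. Replace $w_i$ by $w_i(1+y_i)\ge0$. The new support has size at most $3M'/4$.

Over all steps that start from a support larger than $m$, the error coefficients sum to at most
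$$\frac{34\sqrt{T/m}}{1-\sqrt{3/4}}\le256\sqrt{T/m}=\delta.$$
So (5) persists, and the process ends with at most $m$ nonzero weights. Setting $s=0$ in (5) gives the first claim. The second follows from $\sum w_ia_i\le2\sum w_ib_i\le6$. ∎

The next lemma removes the ambient dimension.

**Lemma 4.** *Let $\|\cdot\|$ be a norm on $\mathbb R^d$ with unit ball $G$, and let $\varepsilon>c_n^*(G,N)$. There is a norm $N_0\le N+3\varepsilon\|\cdot\|$ whose body satisfies $\tau(K_0,K)\le7n$.*

*Proof.* Let $B$ be the body of $\|\cdot\|$, that is, the dual unit ball. Put $\gamma_j=c_{2^jn}(G,N)$, and let $J$ be the first index with $\gamma_J=0$. By compactness there are subspaces $E_j$ of codimension at most $2^jn$ on which $N\le\gamma_j\|\cdot\|$.

Let $z\in K$. By Hahn–Banach there are $r_j\in\gamma_jB$ with $z-r_j\in E_j^\perp$. Since $r_J=0$, we have $z=(z-r_0)+\sum_{j<J}(r_j-r_{j+1})$. Thus
$$K\subset Y+\sum_{j<J}2\gamma_jY_j,\qquad Y=(K+\gamma_0B)\cap E_0^\perp,\qquad Y_j=B\cap(E_j^\perp+E_{j+1}^\perp).$$
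Here $\dim Y\le n$ and $\dim Y_j\le3\cdot2^jn$. Put $b_j=\sqrt{2^j\gamma_j\varepsilon}$ and
$$K_0=\varepsilon B+Y+\sum_{j<J}b_jY_j.$$
Since $\gamma_0\le\varepsilon$ and $\sum b_j\le\varepsilon$, we have $K_0\subset K+3\varepsilon B$. By Lemma 1(d),
$$\tau(K_0,K)\le n+\sum_{j<J}2\gamma_j\frac{3\cdot2^jn}{b_j}=n+6n\sum_{j<J}\sqrt{2^j\gamma_j/\varepsilon}\le7n.\qquad∎$$

**Proof of Theorem C.** Apply Lemma 3 with the norm $N_0$ of Lemma 4, $T=7n$ and accuracy $\delta/3$. For the last statement, factor out the kernel of $N$ and apply Lemma 3 with $N_0=N$ and accuracy $\delta/2$. In that case $\tau(K,K)\le\dim X$. ∎

For a finite subset $S$ of a symmetric convex set $F$, write $F_S=\operatorname{conv}(S\cup-S)$. This is the unit ball of a norm on $\operatorname{span}S$, and $c_k(F_S,N)\le c_k(F,N)$.

**Lemma 5.** *Let $F$ be a symmetric convex set, and let $N=\sum_{i=1}^MN_i$ be a sum of seminorms on its span. If $\varepsilon>c_n^*(F,N)$, then*
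$$\sum_{i=1}^M\ \sup_{f\in F}\frac{N_i(f)}{N(f)+3\varepsilon}\le7n.$$

*Proof.* Given $f_1,\dots,f_M\in F$, apply Lemma 4 to $F_S$ with $S=\{f_1,\dots,f_M\}$. Lemma 1(c) gives $N_i(f_i)\le\tau(K_0,K_i)(N(f_i)+3\varepsilon)$. The numbers $\tau(K_0,K_i)$ sum to at most $7n$. ∎

## 4. Proof of Theorem B

Let $\mu$ be a probability measure. A *partition* is a finite partition $\mathcal A$ of $D$ into measurable sets of positive measure. Write $f_A$ for the mean of $f$ over $A$, and put $\Pi f=\sum_{A\in\mathcal A}f_A1_A$.

**Lemma 6.** *Let $F$ be admissible in $L_p$, and suppose that $c_k(F,L_p)\to0$ or $e_k(F,L_p)\to0$. For every $\eta>0$ there is a partition with $\|f-\Pi f\|_p\le\eta$ on $F$.*

*Proof.* We first check that $F$ is precompact. This is clear if $e_k\to0$. Otherwise, given $t>0$, choose $E$ of finite codimension with $\|f\|_p\le t$ on $F\cap E$. Modulo $E$, finitely many translates of $tF$ cover $F$. The difference of two members of $F$ in the same translate lies in $2tF+(2+2t)(F\cap E)$, so its norm is $O(t)$. Hence $F$ is precompact.

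Now approximate a finite net of $F$ by simple functions, take a common partition, and use that $\Pi$ is a contraction on $L_p$. ∎

Put $\eta=\delta\varepsilon/26$.

**Step 1.** *There is a partition such that $H=\sup_{f\in F_0}|f-\Pi f|$ satisfies $\int H\,d\mu\le\eta$.*

Write $c_k=c_k(F,L_1)$. For $k=2^jn$,
$$kc_k^*=n\Big(\sum_{i\ge j}\sqrt{2^ic_{2^in}}\Big)^2\longrightarrow0\qquad(j\to\infty).$$
So we can choose $k$ and $\varepsilon'>2c_k^*$ with $28k\varepsilon'\le\eta$. By Lemma 6, choose a partition with $R(f):=\|f-\Pi f\|_1\le\varepsilon'$ on $F$. Since $R\le2\|\cdot\|_1$, we have $c_k^*(F,R)<\varepsilon'$.

Given $f_1,\dots,f_M\in F_0$, split $D$ into disjoint measurable sets $D_i$ such that on $D_i$ the function $|f_i-\Pi f_i|$ is the largest of these $M$ functions. The seminorms $R_i(f)=\int_{D_i}|f-\Pi f|\,d\mu$ sum to $R$. Lemma 5 gives
$$\int\max_i|f_i-\Pi f_i|\,d\mu=\sum_iR_i(f_i)\le7k\cdot4\varepsilon'\le\eta.$$
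Monotone convergence proves the claim. By admissibility, $|f-\Pi f|\le H$ holds at every point of $D$ for every $f\in F$.

**Step 2: selecting cells.** Put $N_A(f)=\mu(A)|f_A|$ and $N=\sum_AN_A$. Then $N(f)=\|\Pi f\|_1\le\|f\|_1$, and $\|f\|_1\le N(f)+\eta$ on $F$. Put
$$h_A=\int_AH\,d\mu,\qquad a_A=\tfrac12\big(\mu(A)+h_A/\eta\big).$$

The set $\Pi F$ is bounded, symmetric, convex and finite-dimensional. Hence $\Pi F\subset2\Pi F_S$ for some finite $S\subset F$. Apply Theorem C to $F_S$ with accuracy $\delta/4$. Each $N_A(f)$ depends only on $\Pi f$, so the resulting weights satisfy
$$|N_w(f)-N(f)|\le\tfrac\delta4\,(N(f)+2\varepsilon)\qquad(f\in F).$$
At most $Cn/\delta^2$ of them are nonzero. Moreover, $\sum w_A\mu(A)\le12$ and $\sum w_Ah_A\le12\eta$.

**Step 3: selecting points.** Choose $x_A\in A$ with $\mu(A)H(x_A)\le h_A$, and put $\lambda_A=w_A\mu(A)$. For $f\in F$,
$$\Big|\sum_A\lambda_A|f(x_A)|-N_w(f)\Big|\le\sum_Aw_Ah_A\le12\eta.$$
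The total error is at most $\frac\delta4(\|f\|_1+2\varepsilon)+13\eta\le\delta(\|f\|_1+\varepsilon)$. ∎

By scaling, Theorem B holds for all finite measures, apart from the bound on $\sum\lambda_i$.

## 5. Entropy numbers control Gelfand widths in $L_1$

Let $B_1^m$ be the unit ball of $\ell_1^m$ and let $\vartheta=1-1/p$. Schütt [Sc] proved
$$e_k(B_1^m,\ell_p^m)\le C\Big(\frac{\log(em/k)}{k}\Big)^{\vartheta}\quad(1\le k\le m),\qquad e_k(B_1^m,\ell_p^m)\le C\,2^{-k/m}m^{-\vartheta}\quad(k\ge m).\tag{6}$$
The next lemma is a standard random section argument.

**Lemma 7.** *Let $G\subset\mathbb R^m$, $1\le k\le m$ and $r>e_k(G,\ell_1^m)$. There is a linear map $\Gamma:\mathbb R^m\to\mathbb R^{8k}$ such that*
$$\|x\|_1\le C\,\frac mk\sqrt{\log(em/k)}\;r\qquad(x\in G\cap\ker\Gamma).$$

*Proof.* By (6), $G$ is covered by $4^k$ Euclidean balls of radius $\rho=Cr\sqrt{\log(em/k)/k}$. Let $\Gamma$ have independent standard Gaussian entries.

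The bound $\mathbb P(\chi^2_l\le l/4)\le e^{-0.3l}$ shows that $\|\Gamma y\|_2\ge\sqrt{2k}\,\|y\|_2$ holds for all centers $y$ with probability at least $1-4^ke^{-2.4k}>1/2$. Also $\mathbb E\|\Gamma\|\le\sqrt m+\sqrt{8k}\le4\sqrt m$, so $\|\Gamma\|\le8\sqrt m$ with probability at least $1/2$. Fix $\Gamma$ with both properties.

If $\Gamma x=0$ and $\|x-y\|_2\le\rho$ for a center $y$, then $\sqrt{2k}\,\|y\|_2\le8\sqrt m\,\rho$. Thus $\|x\|_1\le\sqrt m\,\|x\|_2\le Cm\rho/\sqrt k$. ∎

**Proposition 8.** *Let $\mu$ be finite, $F$ admissible in $L_1$, $n\ge1$ and $\alpha>1$. Then*
$$c_{8n}^*(F,L_1)\le C_\alpha\,e_n^{(\alpha)}(F,L_1).$$

*Proof.* Since $e^{(\alpha)}_{2^jn}\le2^{-j\alpha}e_n^{(\alpha)}$, it suffices to prove, for every $n$, that
$$c_{8n}\le C_\alpha e_n^{(\alpha)}.\tag{7}$$

*First let $F=F_S$ with $S$ finite.* Then
$$Q=\sup_{k\ge n}\,(k/n)^\alpha c_{8k}$$
is finite. Fix integers $R\ge1$ and $k\ge n$, and let $\varepsilon>c^*_{8Rk}$. Apply Theorem B with index $8Rk$ and $\delta=1/2$. Let $Uf$ list the real and imaginary parts of the numbers $\lambda_if(x_i)$, padded with zeros to length $CRk$. For $f\in F$,
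$$\|f\|_1\le2\|Uf\|_1+\varepsilon,\qquad\|Uf\|_1\le3\|f\|_1+\varepsilon.$$
Applying the second inequality to $(f-f')/2\in F$ gives $e_k(UF,\ell_1)\le6e_k+2\varepsilon$. Lemma 7 and the first inequality, used on $F\cap\ker(\Gamma U)$, now give
$$c_{8k}\le CR\sqrt{\log(eR)}\,(e_k+\varepsilon).$$

Let $\varepsilon$ decrease to $c_{8Rk}^*$, which is at most $\kappa_\alpha Q(Rk/n)^{-\alpha}$. Multiply by $(k/n)^\alpha$ and take the supremum over $k\ge n$:
$$Q\le CR\sqrt{\log(eR)}\,\big(e_n^{(\alpha)}+\kappa_\alpha R^{-\alpha}Q\big).$$
Since $\alpha>1$, we can choose $R=R(\alpha)$ so that the coefficient of $Q$ on the right is at most $1/2$. This proves (7) for $F_S$.

*Now let $F$ be general.* Put $b=\sup_{f\in F}\|f\|_1$ and $c=C_\alpha e_n^{(\alpha)}(F,L_1)$, which we may assume finite. For each finite $S\subset F$ there is $E_S\subset\operatorname{span}S$ of codimension at most $8n$ with $\|f\|_1\le c$ on $F_S\cap E_S$.

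Give $\operatorname{span}S$ the norm with unit ball $F_S$. Auerbach's lemma in the quotient by $E_S$ gives functionals $\varphi_1^S,\dots,\varphi_{8n}^S$ of norm at most 1 such that $\operatorname{dist}(f,E_S)\le\sum_i|\varphi_i^S(f)|$. An element of $F_S$ at distance $t$ from $E_S$ lies in $tF_S+(1+t)(F_S\cap E_S)$. Therefore
$$\|f\|_1\le c+(b+c)\sum_i|\varphi_i^S(f)|\qquad(f\in F_S).$$

Take an ultrafilter on the finite subsets of $F$ that contains $\{S:S\supset S_0\}$ for every finite $S_0$. Along it, the $\varphi_i^S$ converge pointwise to linear functionals $\varphi_i$ on $\operatorname{span}F$. Every $f\in F$ in their common kernel has $\|f\|_1\le c$. This proves (7). ∎

## 6. Proofs of Theorem A and its corollaries

We may assume that $\mu$ is a probability measure. Indeed, choose $\rho>0$ with $\int\rho\,d\mu=1$, and replace $\mu$ by $\rho\mu$ and $f$ by $\rho^{-1/p}f$.

If every $f\in F$ vanishing at $x_1,\dots,x_m$ has $\|f\|_p\le r$, then $g_m\le2r$. To see this, output any $f'\in F$ that matches the data, and note that $(f-f')/2\in F$.

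For $p=1$, Theorem B with $\delta=1/2$ therefore gives $g_{Cn}\le2c_n^*$. Proposition 8 then gives the entropy bound.

Now let $1<p\le\infty$ and $1/p+1/q=1$. If $u\ge0$ and $\|u\|_q\le1$, then $\|uf\|_1\le\|f\|_p$. So $F$ is admissible in $L_1(u\mu)$, and its Gelfand widths and entropy numbers there are at most those in $L_p(\mu)$. Both bounds of Theorem A follow from the next lemma. For the entropy bound, use it with $8n$ in place of $n$, together with Proposition 8.

**Lemma 9.** *Let $F$ be as in Lemma 6. Suppose that $\varepsilon>c_n^*(F,L_1(u\mu))$ for all $u\ge0$ with $\|u\|_q\le1$. Then $g_{Cn}(F,L_p)\le10(14n)^{1/q}\varepsilon$.*

*Proof.* Choose a partition $\mathcal A$ with $\|f-\Pi f\|_p\le\varepsilon$ on $F$. Let $\mathcal U$ be the compact convex set of functions $u=\sum_Au_A1_A\ge0$ with $\|u\|_q\le1$. For $u\in\mathcal U$ define
$$N^u(f)=\sum_A\mu(A)u_A|f_A|\le\|uf\|_1,\qquad\omega_A(u)=\sup_{f\in F}\frac{|f_A|}{N^u(f)+3\varepsilon}.$$
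The means $f_A$ are bounded on $F$, so $\omega_A$ is continuous. Lemma 5 gives $\sum_A\mu(A)u_A\omega_A(u)\le7n$. Hence
$$\Psi(u)_A=\Big(\frac12+\frac{u_A\omega_A(u)}{14n}\Big)^{1/q}$$
defines a continuous map $\mathcal U\to\mathcal U$. By Brouwer's theorem it has a fixed point $u$. This point satisfies $u_A>0$ and $\omega_A(u)\le14n\,u_A^{q-1}$, that is,
$$|f_A|\le14n\,u_A^{q-1}\,(N^u(f)+3\varepsilon)\qquad(f\in F).$$

For $p<\infty$ we have $(p-1)(q-1)=1$, and so
$$\|\Pi f\|_p^p=\sum_A\mu(A)|f_A|^{p-1}|f_A|\le(14n)^{p-1}(N^u(f)+3\varepsilon)^{p-1}N^u(f).$$
Thus, for $p=\infty$ as well,
$$\|\Pi f\|_p\le(14n)^{1/q}\,(\|uf\|_1+3\varepsilon).$$

Apply Theorem B to $u\mu$ with $\delta=1/2$. Any $f\in F$ vanishing at the resulting $Cn$ points has $\|uf\|_1\le\varepsilon$. Hence $\|f\|_p\le5(14n)^{1/q}\varepsilon$. ∎

**Proof of Corollary 1.** Part (b) is Theorem A with an exponent in $(1,\alpha)$. For (a), combine (b) with $c_{2n}\le g_n$ and Carl's inequality [C],
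$$n^\gamma e_n\le C_\gamma\max_{0\le k\le n}(k+1)^\gamma c_k,$$
used with some $\gamma>\alpha$. ∎

**Proof of Corollary 2.** We may assume that $n$ is large in terms of $\alpha$. Put $F'=F+[-1,1]\cdot1$, so that $e_k(F',\ell_\infty)\le C_\alpha k^{-\alpha}$. Write $\|f\|_\nu=\int|f|\,d\nu$. Since $F'$ is precompact in the uniform norm, there is a finitely supported probability measure $\nu_0$ with $\|f\|_\mu\le\|f\|_{\nu_0}+n^{-\alpha}$ on $F'$. We repeatedly halve its support.

Put $\gamma=\alpha/(8+4\alpha)$ and $c=(1-2^{-\gamma})/2$. Suppose that $\nu$ has $M>n$ atoms and mass at most 4. Let
$$\delta=c\,(n/M)^\gamma,\qquad k=\lfloor\delta^2M/(16C_0)\rfloor\ge1,$$
where $C_0$ is the constant of Theorem B. The space $L_1(\nu)$ has dimension at most $2M$, so the volumetric covering bound gives $e_{k+i}(F',L_1(\nu))\le C_\alpha2^{-i/(2M)}k^{-\alpha}$. Proposition 8 with exponent 2 yields
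$$c_{8k}^*(F',L_1(\nu))\le C_\alpha(M/k)^2k^{-\alpha}\le C_\alpha'\delta^{-4-2\alpha}M^{-\alpha}<\varepsilon:=C_\alpha''n^{-\alpha}\le1.$$
Theorem B gives a measure $\nu'$ with at most $M/2$ atoms such that, on $F'$,
$$(1-\delta)(\|f\|_\nu+\varepsilon)\le\|f\|_{\nu'}+\varepsilon\le(1+\delta)(\|f\|_\nu+\varepsilon).$$

The values of $\delta$ over all steps sum to at most $1/2$. So $\|f\|_\nu+\varepsilon$ stays within a factor 2 of its initial value. Taking $f=1$ shows that the mass stays at most 4. We end with at most $n$ atoms, and any $f\in F$ vanishing on them satisfies $\|f\|_\mu\le\varepsilon+n^{-\alpha}$. ∎

## 7. Sharpness

If $f\in F$ vanishes at the sample points, every method using these points has error at least $\|f\|_p$, since it cannot distinguish $f$ from $-f$.

**The exponent and the threshold.** The following example is of the classical Besov type; compare [NW]. On $[0,1)$, let $\Pi_j$ average over the dyadic intervals of length $2^{-j}$. Put $\Delta_0=\Pi_0$ and $\Delta_j=\Pi_j-\Pi_{j-1}$. Let $\alpha\ge1$ and $\vartheta=1-1/p$, and assume $\sigma:=\alpha-\vartheta>0$. The class
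$$F_\alpha=\{\text{real dyadic step functions }f:\ \|\Delta_jf\|_1\le2^{-j\alpha}\text{ for all }j\ge0\}$$
is admissible in $L_p$. The set $\Delta_jF_\alpha$ lies in an isometric copy of $2^{-j\sigma}B_1^{2^j}\subset\ell_p^{2^j}$.

Fix $l$. Assign $\lfloor2^{l-\sigma(j-l)/2}\rfloor$ bits to each level $j>l$. By (6), these levels contribute an error of order at most
$$\sum_{j>l}2^{-j\sigma}\big((j-l)2^{-l+\sigma(j-l)/2}\big)^{\vartheta}=O(2^{-l\alpha}).$$
For $j\le l$, a budget of $C_\alpha2^j(l-j+1)$ bits gives error $2^{-l\alpha}2^{j-l}$. The total budget is $O(2^l)$, so $e_n(F_\alpha,L_p)=O(n^{-\alpha})$.

For $p\le2$, the first bound in (6) also holds for Gelfand widths [K, GG]. The same allocation for $j>l$, with all coordinates measured for $j\le l$, gives $c_n(F_\alpha,L_p)=O(n^{-\alpha})$.

Given $n$ points, choose $j$ with $n<2^{j-1}\le2n$. Some Haar function with support of length $2^{1-j}$ vanishes at all the points. Scaled to have $L_1$-norm $2^{-j\alpha}$, it lies in $F_\alpha$ and has $L_p$-norm at least $2^{-j\sigma-1}$. Thus
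$$g_n(F_\alpha,L_p)\ge\tfrac12(4n)^{-\alpha+1-1/p}.$$
So the exponent $1-1/p$ is sharp for entropy numbers for all $p$, and for Gelfand widths for $p\le2$. For $\alpha>1$, completing $\operatorname{span}F_\alpha$ in the norm $\sup_j2^{j\alpha}\|\Delta_jf\|_1$ gives a separable Banach space with continuous point evaluations and the same bounds.

Now let $\alpha=1$ and $p<\infty$. Cover the sample points by disjoint, arbitrarily short dyadic intervals $I_i$ of distinct lengths. Then $f=\frac14(1-\sum_i1_{I_i})$ belongs to $F_1$ and vanishes at the points. Hence $g_n(F_1,L_p)\ge1/4$ for all $n$, and the condition $\alpha>1$ cannot be dropped.

**The form of $c_n^*$.** One might expect $g_{Cn}(F,L_1)$ to be bounded by a multiple of the tail mean $\frac1n\sum_{k\ge n}c_k$. This fails for every fixed integer $C\ge1$.

Put $m=Cn$. Let $D$ be the disjoint union of sets $D_1,\dots,D_n$ of sizes $M_j=2^jm$, with counting measure. Let $F$ consist of the real functions that on each $D_j$ have the form $t_j+h_j$, with a constant $|t_j|\le1/M_j$ and $\|h_j\|_1\le1/M_j$.

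If $f\in F$ has sum zero over $D_j$, then $\|f1_{D_j}\|_1\le2/M_j$. Measuring all $n$ block sums, and all values on the first few blocks, gives $c_k\le8/k$ for $k\ge n$. Also $c_k=0$ for $k\ge2^{n+1}m$. For fixed $C$, it follows that
$$\frac1n\sum_{k\ge n}c_k=O(1),\qquad c_n^*=O(n).$$

Suppose that $m_j$ of $m$ sample points lie in $D_j$. Let $f$ vanish at these points and equal $1/(M_j(m_j+1))$ on the rest of $D_j$. Then $f\in F$, and
$$\|f\|_1\ge\sum_{j=1}^n\frac1{2(m_j+1)}\ge\frac{n^2}{2(m+n)}\ge\frac n{4C}.$$
So for these classes $g_{Cn}$ is at least of the order of $c_n^*$, and it exceeds the tail mean by a factor of order $n$.
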